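\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\oo}{\omega_1}
\newcommand{\cont}{\mathfrak c}
\newcommand{\R}{\mathbb R}
\newcommand{\kcal}{\mathcal K}
\newcommand{\ucal}{\mathcal U}
\newcommand{\alg}{\mathfrak A}
\newcommand{\pfin}{\mathcal P(\omega)/\mathrm{fin}}
\newcommand{\prE}{\mathsf E}
\newcommand{\prH}{\mathsf H}
\newcommand{\rest}{\mathord{\restriction}}
\newcommand{\tv}[1]{[\![#1]\!]}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\fn}{\operatorname{Fn}}

\title[Embedding principles]{Embedding principles from adding Cohen and random reals}
\author{Claude}
\date{Autonomous unpublished manuscript}

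\begin{document}

\begin{abstract}
We isolate two consequences of CH, one about ccc Boolean algebras and one about
ultrapowers of $\R$. The first remains true after adding $\kappa$ Cohen reals
to a model of CH, and the second after adding $\kappa$ random reals, provided
that the ground model has a splendid space of size $\kappa$. This covers every
$\omega_n$ and, over $L$, every $\kappa$ of uncountable cofinality.

The applications are in section \ref{sc:appl}. It is consistent with an
arbitrarily large continuum that $C(K)$ has a discontinuous homomorphism into
a Banach algebra for every infinite compact Hausdorff space $K$. Moreover, the
measure algebra embeds into $\pfin$ in all the Cohen models above.
\end{abstract}

\maketitle

\section{Introduction}

How much of CH is left after many reals have been added side by side?
Juh\'asz, Soukup and Szentmikl\'ossy \cite{JSS} dealt with one half of this
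question. Their principles say that large matrices of subsets of $\omega$ have
homogeneous parts, and they imply that many objects, such as long chains in
$\pfin$, do {\em not} exist. Several of these conclusions had first been
obtained for $\omega_2$ Cohen reals, and the principles showed that the number
of reals is irrelevant.

The other half concerns objects that {\em do} exist under CH. Two well-known
examples are a discontinuous homomorphism of $C(K)$, which solves Kaplansky's
problem, and an embedding of the measure algebra into $\pfin$. Both survive the
addition of $\omega_2$ Cohen reals \cite{Wo,DH2}. Here the number of reals is
essential to the proofs, which approximate the extension by a chain of pieces
of size $\oo$. As far as we know, the largest continuum that has been obtained
together with a discontinuous homomorphism is $\omega_3$ \cite{Du}, and the
problem about the measure algebra has remained open even for $\omega_3$ Cohen
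reals.

In this paper we remove both restrictions. We formulate two principles, $\prE$
and $\prH$, and prove the following. Suppose that the ground model satisfies CH
and $\oo\le\kappa<\omega_\omega$, or that it is $L$ and $\kappa$ is any cardinal
of uncountable cofinality. Then $\prE$ holds after adding $\kappa$ Cohen reals,
and $\prH$ holds after adding $\kappa$ random reals.

Principle $\prH$ yields discontinuous homomorphisms. Thus no lower bound on the
continuum makes all homomorphisms of $C(K)$ continuous. Principle $\prE$ embeds
every definable ccc Boolean algebra into $\pfin$. In particular, it makes every
compact space of weight at most $\cont$ with a strictly positive measure a
continuous image of $\omega^*$. No forcing is used in deriving these
consequences.

\section{The principles}\label{sc:princ}

By Parovi\v cenko's theorem, CH implies that every Boolean algebra of size at
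most $\cont$ embeds into $\pfin$. This fails once $\omega_2$ Cohen reals are
added, as there are then no $\omega_2$-chains in $\pfin$; see \cite{Ku,JSS}.
Our first principle retains a part of the theorem.

\begin{definition}
A Boolean algebra $B$ is {\em definable} if there is a surjection $y\mapsto[y]$
from $2^\omega$ onto $B$ such that the relations $[y_0]\wedge[y_1]=[y_2]$ and
$-[y_0]=[y_1]$ on $2^\omega$ are definable from ordinals and a real.
\end{definition}

\begin{definition}
Principle $\prE$ says that every definable ccc Boolean algebra embeds into
$\pfin$.
\end{definition}

Call a linear order {\em short} if it has no strictly monotone sequence of
length $\oo$. An element of an ordered field extending $\R$ is {\em finite} if
it lies between two reals. The standard part of a finite element $a$ is denoted
by $\st a$.

\begin{definition}
Principle $\prH$ says that, for some free ultrafilter $\ucal$ on $\omega$, the
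field $\R^\omega/\ucal$ is the union of an increasing $\oo$-sequence of short
real closed subfields containing $\R$.
\end{definition}

In the terminology of \cite{DW2}, such an ultrapower is a $\beta_1$-field. The
following piece of standard valuation theory allows us to work with subfields
that do not contain $\R$. Applied to countable subfields, it also shows that CH
implies $\prH$.

\begin{lemma}\label{lm:val}
Let $F$ be a short real closed subfield of $\R^\omega/\ucal$ which contains the
standard parts of its finite elements. Then the real closure $F'$ of $F(\R)$ in
$\R^\omega/\ucal$ is short.
\end{lemma}

\begin{proof}
Let $v$ be the natural valuation, so that $v(a)\ge0$ iff $a$ is finite. The
value group of $F$ is short and divisible. Let $T$ be a transcendence basis of
$\R$ over $F\cap\R$. Suppose that $P$ is a polynomial over $F$ whose largest
coefficient has absolute value $1$, and that $\bar r$ is a tuple of distinct
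elements of $T$. Taking standard parts of the coefficients, we see that
$\st P(\bar r)\ne0$. Hence $F(T)$ has the same value group as $F$. By
divisibility, so does its algebraic extension $F'$.

Suppose that $\langle a_i:i<\oo\rangle$ is strictly increasing in $F'$. For
fixed $i$ the values $v(a_j-a_i)$, $j>i$, are non-increasing, so they are
eventually equal to some $\gamma_i$. The $\gamma_i$ are non-decreasing, so they
equal some $\gamma$ for all $i\ge i_0$. Choose $t>0$ with $v(t)=\gamma$. The
reals $\st((a_j-a_{i_0})/t)$, $j>i_0$, form a non-decreasing $\oo$-sequence
which is not eventually constant. This is impossible. Decreasing sequences are
excluded by changing signs.
\end{proof}

\section{Consistency of the principles in the Cohen and random models}

A Hausdorff space is {\em splendid} if it is locally countable and every
countable subset has compact closure. We write $S(\kappa)$ if there is a
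splendid space of cardinality $\kappa$. We use the following theorem of
Juh\'asz, Nagy and Weiss \cite{JNW}.

\begin{fact}\label{f:spl}
$S(\omega_n)$ holds for every $n<\omega$. If $V=L$, then $S(\kappa)$ holds for
every cardinal $\kappa$ of uncountable cofinality.
\end{fact}

Throughout this section the ground model $V$ satisfies CH, $\kappa$ is
uncountable, and $X\in V$ is a splendid space with underlying set $\kappa$.
Let $\kcal$ be the family of its compact open sets. Compact subsets of $X$ are
countable, so $X$ is locally compact and zero-dimensional, and $|\kcal|=\kappa$.
Moreover:
\begin{enumerate}
\item[(K1)] every countable subset of $X$ is contained in a member of $\kcal$;
\item[(K2)] for each $J\in\kcal$ the family $\{J\cap J':J'\in\kcal\}$ is
countable.
\end{enumerate}
In particular $\kappa^\omega=\kappa$, so $\cont=\kappa$ in both extensions.

Let us describe the plan. As in the reduction and homogeneity lemmas of
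\cite{JSS}, we move names around by permutations of coordinates. However, we
cannot pass to a large subfamily, since all names must be treated at once. The
difficulty is that their supports are infinite and overlap, and $X$ is used to
control the overlaps.

For $\prE$, we cut each support at time $n$ into at most $n+1$ pieces, and
replace the generic on these pieces by finitely many indiscernible Cohen reals.
For $\prH$, we construct a locally finite group of permutations of $X$ under
which the names have only $\oo$ orbits. Averaging over this group produces an
invariant name for an ultrafilter. Symmetry then excludes uncountable chains in
any countably many orbits. Morasses and Davies trees have been used for related
purposes by Dumas \cite{Du} and by Brian and Dow \cite{BD}.

We begin with two lemmas on finite approximations in $V$. The first is due to
Kennedy and Shelah \cite{KS}. ``Almost all'' will mean ``all but finitely
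many''.

\begin{lemma}\label{lm:ks}
There are sets $u_{\xi,n}\subseteq\xi+1$, for $\xi<\oo$ and $n<\omega$, such that
\begin{enumerate}
\item $\xi\in u_{\xi,n}$ and $|u_{\xi,n}|\le n+1$;
\item if $\eta\in u_{\xi,n}$ then $u_{\eta,n}=u_{\xi,n}\cap(\eta+1)$;
\item if $\eta<\xi$ then $\eta\in u_{\xi,n}$ for almost all $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use recursion on $\xi$ and also arrange that $|u_{\xi,n}|/n\to0$. Put
$u_{0,n}=\{0\}$. For $\xi>0$ let $\eta_0\le\eta_1\le\cdots$ be cofinal in the
set $\xi$. Let $m(n)$ be the largest $m\le n$ such that
$\eta_0,\dots,\eta_m\in u_{\eta_m,n}$ and $|u_{\eta_m,n}|\le n/(m+1)$. Put
$u_{\xi,n}=u_{\eta_{m(n)},n}\cup\{\xi\}$, or $u_{\xi,n}=\{\xi\}$ if there is no
such $m$. The inductive hypothesis gives $m(n)\to\infty$, and all requirements
follow.
\end{proof}

\begin{lemma}\label{lm:own}
There are functions $o^J_n:J\to\kcal$, for $J\in\kcal$ and $n<\omega$, such that
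\begin{enumerate}
\item $x\in o^J_n(x)$ for $x\in J$, and $|\ran o^J_n|\le n+1$;
\item for any $J,J'$, the functions $o^J_n$ and $o^{J'}_n$ agree on $J\cap J'$
for almost all $n$;
\item for $x\in J$, the sequence $\langle o^J_n(x):n<\omega\rangle$ is
eventually constant.
\end{enumerate}
\end{lemma}

\begin{proof}
We use recursion along a well-ordering of $\kcal$ and also arrange that
$|\ran o^J_n|/n\to0$. For the first $J$ let $o^J_n$ have constant value $J$.
For a later $J$, use (K2) to choose earlier sets $J_i$, $i<\omega$, such that
the trace on $J$ of any earlier set is one of the $J\cap J_i$.

Let $m(n)$ be the largest $m$ with $1\le m\le n$ for which the functions
$o^{J_i}_n$, $i<m$, are pairwise compatible and take at most $n/m$ values
altogether. If there is none, let $m(n)=0$. Put $o^J_n(x)=o^{J_i}_n(x)$ if
$x\in J_i$ for some $i<m(n)$, and $o^J_n(x)=J$ otherwise.

Again $m(n)\to\infty$. This gives (1), (3) and the additional requirement. If
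$J'$ precedes $J$ and $J\cap J'=J\cap J_i$, then $o^J_n=o^{J_i}_n=o^{J'}_n$ on
this set for almost all $n$. This gives (2).
\end{proof}

Let $G$ be $\fn(X,2)$-generic over $V$, and put $z=\bigcup G:X\to2$. Fix in $V$
injections $e_\alpha:\omega\to X$, $\alpha<\oo$, with disjoint ranges, and put
$d_\alpha=z\circ e_\alpha$. Every finite binary sequence is an initial segment
of uncountably many $d_\alpha$. Borel functions coded in $V$ are identified
with their reinterpretations in $V[G]$.

\begin{lemma}\label{lm:hom}
Suppose that $J\in V$ is a countable subset of $X$, that $\varphi$ is a formula
with parameters in $V$, and that $V[G]\models\varphi(z\rest J)$. Then there is a
finite $J^*\subseteq J$ such that $V[G]\models\varphi(z\circ e)$ whenever
$e:J\to X$ is an injection in $V$ and $z\circ e$ agrees with $z$ on $J^*$.
\end{lemma}

\begin{proof}
Some $p\in G$ forces $\varphi(\dot z\rest J)$. By the weak homogeneity of
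$\fn(X\setminus J,2)$, so does $p\rest J$. Let $J^*$ be the domain of
$p\rest J$. Now extend $e$ to a permutation of $X$ and apply the induced
automorphism of the forcing.
\end{proof}

\begin{lemma}[Box lemma]\label{lm:box}
In $V[G]$, let $B$ be a ccc algebra which is definable with parameters in $V$.
Let $\sigma:(2^\omega)^k\to2^\omega$ be a Borel function coded in $V$. Suppose
that $[\sigma(d_{\beta_0},\dots,d_{\beta_{k-1}})]\ne0$, where the $\beta_l$ are
distinct. Then for all $n,L<\omega$ there are disjoint finite sets
$A_l\subseteq\oo$, $l<k$, of size at least $L$, such that
$d_\alpha\rest n=d_{\beta_l}\rest n$ for $\alpha\in A_l$ and
$$
\bigwedge\bigl\{[\sigma(d_{\alpha_0},\dots,d_{\alpha_{k-1}})]:
\alpha_l\in A_l\text{ for }l<k\bigr\}\ne0.
$$
\end{lemma}

\begin{proof}
Start with $A_l=\{\beta_l\}$. It suffices to show that any one $A_l$ can be
doubled in size while the others are kept fixed. By lemma \ref{lm:hom} there is
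$n'\ge n$ such that the meet remains nonzero when the elements $\alpha\in A_l$
are replaced by distinct new ordinals $\alpha'$ with
$d_{\alpha'}\rest n'=d_\alpha\rest n'$. There are uncountably many pairwise
disjoint replacements of this kind. Since $B$ is ccc, two of them have
compatible meets. Their union is the required set.
\end{proof}

\begin{theorem}\label{tm:E}
If CH and $S(\kappa)$ hold and $\kappa>\omega$, then $\prE$ holds after adding
$\kappa$ Cohen reals.
\end{theorem}

\begin{proof}
Let $B\in V[G]$ be a nontrivial definable ccc algebra. Adding countably many
Cohen coordinates preserves CH, (K1) and (K2), and we shall make no other use
of the topology. So we may assume that the parameters defining $B$ lie in $V$.
Fix in $V$ a well-ordering of $\kcal$ and injections $\nu_D:D\to\omega$ for
$D\in\kcal$.

{\em Step 1: representing the elements of $B$.}
For $b\in B$ choose a nonempty $J_b\in\kcal$ and a Borel function
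$F_b:2^{J_b}\to2^\omega$ coded in $V$, with $b=[F_b(z\rest J_b)]$. Given $n$,
list $\ran o^{J_b}_n$ increasingly as $D_0,\dots,D_{k-1}$. Define
$\sigma_{b,n}(y_0,\dots,y_{k-1})=F_b(y)$, where $y\in2^{J_b}$ is given by
$$
y(x)=y_l(\nu_{D_l}(x))\quad\text{if }o^{J_b}_n(x)=D_l.
$$
The sequence $\langle\sigma_{b,n}:n<\omega\rangle$ is coded in $V$. By CH we
can enumerate as $\langle\sigma^\xi_n:n<\omega\rangle$, $\xi<\oo$, all sequences
of Borel functions coded in $V$ whose $n$th term maps $(2^\omega)^k$ to
$2^\omega$ for some $k\le n+1$. Choose $\xi_b$ so that
$\sigma_{b,n}=\sigma_n^{\xi_b}$ for all $n$.

Let $Q_n=2^n\times(n+1)$, where $2^n$ is the set of binary sequences of length
$n$. The members of $Q_n$ are called {\em colours}. For $D\in\kcal$ define
$z_D\in2^\omega$ by $z_D(\nu_D(x))=z(x)$, with value $0$ outside $\ran\nu_D$.
Since $|\kcal|=\kappa$, the model $V[G]$ contains a function
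$r:\kcal\times\omega\to\omega$ which is Cohen generic over $V$. Put
$$
\col_n(D)=\bigl(z_D\rest n,\ \min(r(D,n),n)\bigr)\in Q_n.
$$
By density, for each $J$ there are infinitely many $n$ such that $\col_n$ is
one-to-one on $\ran o^J_n$.

Let $W$ be a linear order. The {\em pattern} of a tuple of distinct elements of
$Q_n\times W$ records the sequence of their colours and, for any two entries of
the same colour, which one comes first in $W$. Let $P_n$ be the finite set of
patterns of tuples of length at most $n+1$, and put $T_n=2^{P_n}$. With $D_l$ as
above, let $\pi_n(b)\in P_n$ be the pattern of
$\langle(\col_n(D_l),D_l):l<k\rangle$.

{\em Step 2: defining the embedding.}
Fix $n$. An {\em array of length $L$} is an injection $a:Q_n\times L\to\oo$
such that $d_{a((s,j),i)}\rest n=s$ for all $(s,j)\in Q_n$ and $i<L$. Arrays of
all finite lengths exist. A {\em subarray} is obtained by selecting equally many
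positions for each colour, keeping their order.

Let $\mathfrak u$ be an ultrafilter on $B$. We say that $(a,\mathfrak u)$
{\em realizes $t\in T_n$ for $\xi$} if
$$
[\sigma^\xi_n(d_{a(w_0)},\dots,d_{a(w_{k-1})})]\in\mathfrak u
\iff t(\text{the pattern of }w)=1
$$
for every tuple $w$ of distinct elements of $Q_n\times L$ whose length $k$ is
the arity of $\sigma^\xi_n$. This property passes to subarrays. The finite
product Ramsey theorem gives a number $R_n(L)\ge L$ with the following property:
for any $\xi$ and $\mathfrak u$, every array of length $R_n(L)$ has a subarray
of length $L$ which, with $\mathfrak u$, realizes some $t$ for $\xi$. Put
$L_{n+1}=3(n+1)$, and $L_m=R_n(L_{m+1})$ for $m\le n$.

Write $u_{\xi,n}=\{\eta_0<\dots<\eta_m\}$, so that $\eta_m=\xi$ and $m\le n$.
Call $\langle t_0,\dots,t_m\rangle$ {\em good for $\xi$} if some pair
$(a,\mathfrak u)$, with $a$ of length $L_{m+1}$, realizes $t_l$ for $\eta_l$ for
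all $l\le m$. If $m=0$ then good sequences exist. If $m>0$ then, by
\ref{lm:ks}(2) and the choice of $L_m$, every sequence good for $\eta_{m-1}$
extends to one good for $\xi$.

For $v\in T_n^{n+1}$ we define $t^\xi_{n,v}\in T_n$ by recursion on $\xi$, in
such a way that $\langle t^{\eta_0}_{n,v},\dots,t^{\eta_m}_{n,v}\rangle$ is good
for $\xi$. We take $t^\xi_{n,v}=v(m)$ if this choice gives a good sequence, and
any value that gives a good sequence otherwise.

Now let $\Omega=\{(n,v):n<\omega,\ v\in T_n^{n+1}\}$ and put
$$
\Phi(b)=\{(n,v)\in\Omega:t^{\xi_b}_{n,v}(\pi_n(b))=1\}.
$$
The set $\Omega$ is countably infinite and has only finitely many points for
each $n$. We show that $\Phi$ induces an embedding of $B$ into
$\mathcal P(\Omega)/\mathrm{fin}$.

{\em Step 3: $\Phi$ is a homomorphism modulo finite sets.}
Suppose that $b_0\wedge b_1=b_2$. Put $J=\bigcup_{i<3}J_{b_i}$ and
$\xi=\max_{i<3}\xi_{b_i}$. The equation is a statement about $z\rest J$; let
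$J^*$ be given for it by lemma \ref{lm:hom}. For almost all $n$ we have:
\begin{enumerate}
\item[(a)] $o=\bigcup_{i<3}o^{J_{b_i}}_n$ is a function;
\item[(b)] $\nu_{o(x)}(x)<n$ for every $x\in J^*$;
\item[(c)] $\xi_{b_i}\in u_{\xi,n}$ for $i<3$.
\end{enumerate}
Fix such an $n$ and any $v$. Let $(a,\mathfrak u)$ witness that
$\langle t^\eta_{n,v}:\eta\in u_{\xi,n}\rangle$ is good. If $D$ is the $j$th
member of $\ran o$, put $\alpha(D)=a(\col_n(D),j)$. This makes sense because
$|\ran o|\le3(n+1)$. Define $e:J\to X$ by
$$
e(x)=e_{\alpha(D)}(\nu_D(x)),\quad\text{where }D=o(x).
$$
This is an injection, and it belongs to $V$ because $\alpha$ is a finite
function. By (b), $z\circ e$ agrees with $z$ on $J^*$. Hence the elements
$b_i'=[F_{b_i}((z\circ e)\rest J_{b_i})]$ satisfy $b_0'\wedge b_1'=b_2'$.

On the other hand, $b_i'$ is obtained by applying $\sigma_{b_i,n}$ to the reals
$d_{\alpha(D)}$, $D\in\ran o^{J_{b_i}}_n$. Their positions in the array have
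pattern $\pi_n(b_i)$. By (c), it follows that $b'_i\in\mathfrak u$ iff
$(n,v)\in\Phi(b_i)$. Thus $\Phi(b_0)\cap\Phi(b_1)=^*\Phi(b_2)$. The same
argument, applied to an equation $-b_0=b_1$, shows that complements are
preserved.

{\em Step 4: if $b\ne0$ then $\Phi(b)$ is infinite.}
Let $J^*\subseteq J_b$ be given by lemma \ref{lm:hom} for the statement
$b\ne0$. There are infinitely many $n$ such that $o=o^{J_b}_n$ satisfies (b) and
the members $D_0,\dots,D_{k-1}$ of its range have distinct colours. Fix such an
$n$. As in step 3,
$[\sigma_{b,n}(d_{\beta_0},\dots,d_{\beta_{k-1}})]\ne0$ whenever the $\beta_l$
are distinct and $d_{\beta_l}\rest n=z_{D_l}\rest n$.

Apply the box lemma with a large $L$. Use $L$ elements of $A_l$ as the entries
of colour $\col_n(D_l)$, and fill in the other colours to obtain an array. Let
$\mathfrak u$ contain the nonzero meet provided by the lemma. Write
$u_{\xi_b,n}=\{\eta_0<\dots<\eta_m\}$. If $L$ is large enough, $m+1$
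applications of Ramsey's theorem give a subarray of length $L_0$ which, with
$\mathfrak u$, realizes some $t_l$ for $\eta_l$ for each $l\le m$.

Then $t_m(\pi_n(b))=1$, and $\langle t_0,\dots,t_l\rangle$ is good for $\eta_l$
for every $l\le m$. If $v$ extends $\langle t_0,\dots,t_m\rangle$, induction on
$l$ gives $t^{\eta_l}_{n,v}=t_l$. Hence $(n,v)\in\Phi(b)$.
\end{proof}

We now return to $V$ and construct the group needed for $\prH$. For $x\in X$
fix a neighbourhood $U(x)\in\kcal$. Let $O(x)$ be the smallest set which
contains $x$ and includes $U(y)$ for each of its points $y$. It is countable
and open.

Write $x\sim x'$ if there is an order preserving homeomorphism
$f:O(x)\to O(x')$ with $f(x)=x'$ and $f[U(y)]=U(f(y))$ for all $y\in O(x)$.
Here the order is that of the ordinals. Such an $f$ is unique, and we denote it
by $f_{x,x'}$. Thus $f_{x,x}$ is the identity and
$f_{x',x''}\circ f_{x,x'}=f_{x,x''}$.

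\begin{definition}
A bijection $g$ between open subsets of $X$ is {\em admissible} if, for every
$x$ in its domain, $x\sim g(x)$ and $g$ agrees with $f_{x,g(x)}$ on a
neighbourhood of $x$. Let $\Gamma$ be the group of admissible permutations of
$X$ which are the identity outside a compact set.
\end{definition}

Admissible maps are homeomorphisms. They are closed under composition, inverses
and restriction to open sets. An admissible map with compact domain is a finite
union of restrictions of maps $f_{x,x'}$ to members of $\kcal$. Consequently
$|\Gamma|\le\kappa$, and
\begin{enumerate}
\item[(K3)] for $K,K'\in\kcal$, only countably many admissible maps have compact
domain contained in $K$ and range contained in $K'$.
\end{enumerate}

\begin{lemma}\label{lm:locfin}
Every finitely generated subgroup $\Delta$ of $\Gamma$ is finite.
\end{lemma}

\begin{proof}
The group $\Delta$ is trivial outside some member of $\kcal$. So it suffices to
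show that $\Delta$ acts through a finite quotient on each $\Delta$-invariant
$K\in\kcal$. We use induction on the Cantor--Bendixson height of $K$, the case
$K=\emptyset$ being trivial.

The top level $T$ of $K$ is finite and invariant. Its pointwise stabilizer
$\Delta_0$ is normal and of finite index in $\Delta$, hence finitely generated.
An admissible map is the identity near each of its fixed points. So there is
$W\in\kcal$ with $T\subseteq W\subseteq K$ which $\Delta_0$ fixes pointwise.
The union $W'$ of the finitely many translates of $W$ is compact, open and
invariant, and $\Delta_0$ fixes it pointwise as well. Finally, $K\setminus W'$
has smaller height than $K$, so the inductive hypothesis applies to it.
\end{proof}

\begin{lemma}\label{lm:delta}
Let $1\le h<\oo$, and let $Y_i\in\kcal$ have height at most $h$ for $i<\oo$.
Then $\langle Y_i:i\in S\rangle$ is a $\Delta$-system for some uncountable $S$.
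\end{lemma}

\begin{proof}
Suppose not. By (K2), each $R\in\kcal$ then includes $Y_i$ for only countably
many $i$. For every clopen $T\subseteq R$ choose a maximal set of indices $i$
such that $Y_i\cap R=T$ and the sets $Y_i\setminus R$ are nonempty and pairwise
disjoint. Only countably many indices are chosen altogether, so some
$R^+\in\kcal$ includes $R$ and all the chosen $Y_i$. By maximality, every
$Y_i\not\subseteq R$ meets $R^+\setminus R$.

Let $\theta$ be the ordinal power $\omega^h$. Using (K1), choose an increasing
sequence $\langle R_\nu:\nu\le\theta\rangle$ in $\kcal$ with
$R_{\nu+1}=R_\nu^+$. Pick $i$ with $Y_i\not\subseteq R_\theta$. The map
$y\mapsto\min\{\nu:y\in R_\nu\}$ from $Y_i\cap R_\theta$ to $[0,\theta]$ is
continuous. Its range is compact and contains all successor ordinals below
$\theta$, so it includes $[1,\theta]$, which has height $h+1$. But a continuous
image of a compact scattered space cannot have greater height.
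\end{proof}

Let $\Gamma$ act on a set $I$. We say that $K\in\kcal$ {\em supports} $s\in I$
if $gs=s$ for every $g\in\Gamma$ that fixes $K$ pointwise. In that case $gs$
depends only on $g\rest K$. We call $I$ {\em small} if every element has a
support and there are at most $\oo$ orbits. Small sets have size at most
$\kappa$.

\begin{lemma}[Exchange lemma]\label{lm:swap}
Let $s_0,\dots,s_{k-1}$ belong to a small $\Gamma$-set, and let
$a_i\in\prod_{l<k}\Gamma s_l$ for $i<\oo$. Then there is an uncountable $S$ such
that for any distinct $i,j\in S$ some $g\in\Gamma$ satisfies $ga_i=a_j$ and
$ga_j=a_i$. In particular, the diagonal action on $\prod_{l<k}\Gamma s_l$ has
only countably many orbits.
\end{lemma}

\begin{proof}
Let $K$ support all the $s_l$. Write $a_i=\langle g_i^ls_l:l<k\rangle$ and put
$Y_i=\bigcup_{l<k}g^l_i[K]$. The height of $Y_i$ is at most that of $K$. By
lemma \ref{lm:delta}, we may assume that the $Y_i$ form a $\Delta$-system, with
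root $R\in\kcal$. By (K3), we may also assume that the partial maps
$$
\{(x,y)\in K\times K:g^l_i(x)=g^m_i(y)\}\quad\text{and}\quad
\{(x,y)\in K\times R:g^l_i(x)=y\}
$$
do not depend on $i$, for any $l,m<k$.

For $i\ne j$ the rule $f(g^l_i(x))=g^l_j(x)$, $x\in K$, now defines an
admissible bijection $f:Y_i\to Y_j$ which is the identity on $R$. Let $g$ equal
$f$ on $Y_i$, $f^{-1}$ on $Y_j$, and the identity elsewhere.
\end{proof}

\begin{lemma}\label{lm:small}
The $\Gamma$-set $X$ is small. If $I$ is small and $Y$ is a Polish space, then
the set of Baire functions $2^I\to Y$ is small.
\end{lemma}

Here a Baire function is a Borel function of countably many coordinates. The
actions are $(gz)(s)=z(g^{-1}s)$ and $(g\sigma)(z)=\sigma(g^{-1}z)$.

\begin{proof}
We first show that $\kcal$ has at most $\oo$ orbits. Put
$O(K)=\bigcup_{x\in K}O(x)$; this is a countable, second countable space. By CH
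and the $\Delta$-system lemma, among any $\omega_2$ members of $\kcal$ there are
two, $K$ and $K'$, with the following property. There is an order preserving
homeomorphism $f:O(K)\to O(K')$ which respects the assignment $U$, maps $K$ onto
$K'$, and is the identity on $O(K)\cap O(K')$. Then $f\rest O(x)=f_{x,f(x)}$ for
$x\in K$. So $f\rest K$ is admissible, and it extends to a member of $\Gamma$ as
in the previous proof. This proves the claim, and it follows that $X$ is small.

Next we show that $I^\omega$ is small. Supports exist by (K1). Choose
representatives $s_\nu$ for the orbits of $I$, with supports $K_\nu$. For
$K\in\kcal$ let $I_K$ be the set of all $gs_\nu$ with $g[K_\nu]\subseteq K$.
Then $gI_K=I_{g[K]}$, and $|I_K|\le\oo$ by (K3). By (K1) every element of
$I^\omega$ lies in some $(I_K)^\omega$. So CH and the first paragraph show that
$I^\omega$ has at most $\oo$ orbits.

Finally, a Baire function is given by an element of $I^\omega$ and a Borel code,
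and $\Gamma$ acts on the former only.
\end{proof}

For $A\subseteq\omega$ write $A^1=A$ and $A^0=\omega\setminus A$. By a measure on
$2^I$ we mean a probability measure on its Baire sets.

\begin{lemma}[Ultrafilter lemma]\label{lm:ultra}
There are a small $\Gamma$-set $I$ and a $\Gamma$-invariant measure $\mu$ on
$2^I$, with measure algebra $\alg$, such that:
\begin{enumerate}
\item $\alg$ is isomorphic to the algebra for adding $\kappa$ random reals;
\item there is an $\alg$-name $\dot\ucal$ for a free ultrafilter on $\omega$ with
$$
g\tv{A(\dot z)\in\dot\ucal}=\tv{(gA)(\dot z)\in\dot\ucal}
$$
for all $g\in\Gamma$ and all Baire functions $A:2^I\to\mathcal P(\omega)$, where
$\dot z$ names the generic point of $2^I$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $I_0=X$. Let $I_{\xi+1}$ be the disjoint union of $I_\xi$ and the set of all
Baire functions $2^{I_\xi}\to\mathcal P(\omega)$, and take unions at limits.
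By lemma \ref{lm:small}, $I_\xi$ is small for every $\xi\le\oo$. Thus each
$A\in I_\xi\setminus X$ is both a coordinate and a function of earlier
coordinates. The bit $z(A)$ will decide whether the set $A(z)$ belongs to the
ultrafilter.

We construct invariant measures $\mu_\xi$ on $2^{I_\xi}$, each projecting onto
the previous ones, such that for every finite $S\subseteq I_\xi\setminus X$
\begin{equation}\tag{$*_S$}
\bigcap_{A\in S}A(z)^{z(A)}\ \text{ is infinite for almost every }z.
\end{equation}
Let $\mu_0$ be the usual product measure, and take projective limits at limit
stages.

Suppose that $\mu_\xi$ is given. The measures on $2^{I_{\xi+1}}$ which project
onto $\mu_\xi$ form a weak$^*$ compact convex set $C$. Let $E\subseteq2^{I_\xi}$
be a Baire set and $W$ a clopen set in the new coordinates. The map
$\lambda\mapsto\lambda(E\times W)$ is continuous on $C$, since $E$ can be
approximated in $\mu_\xi$ by clopen sets. For finite
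$S\subseteq I_{\xi+1}\setminus X$, the event in $(*_S)$ is a finite disjoint
union of such rectangles. Hence the set $C_S$ of those $\lambda\in C$ which
satisfy $(*_S)$ is closed and convex.

It is also nonempty. Indeed, for $\mu_\xi$-almost every $z\in2^{I_\xi}$ the
intersection over $S\cap I_\xi$ is infinite. The sets $A(z)$,
$A\in S\setminus I_\xi$, cut it into finitely many pieces. Give the new
coordinates in $S$ the values describing the first infinite piece, and give the
other new coordinates the value $0$. The image of $\mu_\xi$ under this
measurable map belongs to $C_S$.

By compactness, $C'=\bigcap_SC_S$ is nonempty. It is compact, convex and
$\Gamma$-invariant. By averaging, every finite subgroup of $\Gamma$ has a fixed
point in $C'$. By lemma \ref{lm:locfin} and compactness, so does $\Gamma$. Let
$\mu_{\xi+1}$ be such a fixed point.

Put $I=I_{\oo}$ and $\mu=\mu_{\oo}$. We have $|I|=\kappa$, and $\alg$ contains
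$\kappa$ independent events of measure $1/2$. So $\alg$ is homogeneous of
Maharam type $\kappa$, and Maharam's theorem gives (1).

Let $\dot\ucal$ name $\{A(\dot z)^{\dot z(A)}:A\in I\setminus X\}$. Every Baire
function on $2^I$ factors through some $2^{I_\xi}$ with $\xi<\oo$. Hence every
subset of $\omega$ in the extension is the value at the generic point of some
$A\in I\setminus X$. By the conditions $(*_S)$, the name $\dot\ucal$ is forced
to be a free ultrafilter. Moreover $\tv{A(\dot z)\in\dot\ucal}$ is the class of
$\{z:z(A)=1\}$, which gives (2).
\end{proof}

The last part of the next proof is a version of Kunen's argument with
isomorphic names \cite{Ku}. The exchange lemma makes it work for $\oo$ names
rather than $\omega_2$.

\begin{theorem}\label{tm:H}
If CH and $S(\kappa)$ hold and $\kappa>\omega$, then $\prH$ holds after adding
$\kappa$ random reals.
\end{theorem}

\begin{proof}
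Take $\alg$ and $\dot\ucal$ from lemma \ref{lm:ultra}, and let $G$ be
$\alg$-generic. Let $M\in V$ be the set of Baire functions $2^I\to\R^\omega$
modulo equality almost everywhere. We regard its members as names for elements
of $\R^\omega/\ucal$; every element has such a name. By lemma \ref{lm:small},
both $M$ and $\alg$ are small $\Gamma$-sets.

The following operations commute with the action of $\Gamma$:
\begin{enumerate}
\item[(i)] the Boolean operations on $\alg$;
\item[(ii)] the coordinatewise field operations on $M$, and the operations
taking coordinatewise the least real root of a monic polynomial with given
coefficients (with value $0$ where undefined);
\item[(iii)] the map $(\sigma,\tau)\mapsto\tv{\sigma<\tau}$, where $<$ is the
order of the ultrapower;
\item[(iv)] the map sending $\sigma$ to the name for the constant sequence with
value $\st\sigma$ (or $0$ if $\sigma$ is not finite).
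\end{enumerate}
For (iii) and (iv) this follows from \ref{lm:ultra}(2).

In $V$, let $N$ be a countable elementary submodel of a large $H(\chi)$ which
contains all these objects. Put
$$
M_N=\Gamma\cdot(M\cap N)\quad\text{and}\quad B_N=\Gamma\cdot(\alg\cap N).
$$
Then $M_N\cup B_N$ is closed under (i)--(iv). Indeed, let
$s_0,\dots,s_{k-1}\in(M\cup\alg)\cap N$. By the exchange lemma,
$\prod_{l<k}\Gamma s_l$ has countably many orbits, so each of them meets $N$.
Thus every tuple from $M_N\cup B_N$ is a translate of a tuple from $N$, and the
operations are equivariant.

It follows that $B_N$ is a subalgebra of $\alg$. Its closure $\alg_N$ in the
measure metric is a complete subalgebra. It also follows that the elements named
by members of $M_N$ form a real closed subfield $F_N$ of $\R^\omega/\ucal$,
which contains the standard parts of its finite elements.

We claim that $F_N$ is short. For $\sigma,\tau\in M_N$ write $\sigma\prec\tau$
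if $\tv{\sigma<\tau}\in G$. This relation belongs to $V[G\cap\alg_N]$. Suppose
that $V[G]$ contains a $\prec$-increasing $\oo$-sequence. The model $V[G]$ is an
extension of $V[G\cap\alg_N]$ by a measure algebra, which has the Knaster
property. Below a condition forcing the sequence to be increasing, choose
conditions deciding its terms, and pass to uncountably many pairwise compatible
ones. This gives a $\prec$-increasing $\oo$-sequence in $V[G\cap\alg_N]$.

Hence there are, in $V$, nonzero $p_i\in\alg_N$ and $\sigma_i\in M_N$ for
$i<\oo$, such that
$$
p_i\wedge p_j\le\tv{\sigma_i<\sigma_j}\quad\text{whenever }i<j.
$$
We may assume that $\mu(p_i)\ge\delta>0$ for all $i$. Choose $b_i\in B_N$ with
$\mu(p_i\triangle b_i)<\delta^2/8$. Since $N$ is countable, we may assume that
all $\sigma_i$ lie in one orbit and all $b_i$ lie in one orbit. By the exchange
lemma, we may further assume that any two of the pairs $(\sigma_i,b_i)$ are
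exchanged by a member of $\Gamma$.

By the Cauchy--Schwarz inequality there are $i<j$ such that $p=p_i\wedge p_j$
has measure greater than $\delta^2/2$. Let $g$ exchange $(\sigma_i,b_i)$ and
$(\sigma_j,b_j)$. Then $g$ preserves $\mu$ and fixes $b_i\wedge b_j$, so
$$
\mu(p\triangle gp)\le2\mu\bigl(p\triangle(b_i\wedge b_j)\bigr)<\delta^2/2.
$$
Thus $p\wedge gp\ne0$. But $p\le\tv{\sigma_i<\sigma_j}$, while
$gp\le\tv{\sigma_j<\sigma_i}$. This contradiction proves the claim.

Since $M$ has at most $\oo$ orbits, there is in $V$ an increasing sequence
$\langle N_\xi:\xi<\oo\rangle$ of models as above whose union meets every orbit.
Then $\R^\omega/\ucal=\bigcup_{\xi<\oo}F_{N_\xi}$. By lemma \ref{lm:val}, the
real closures of the fields $F_{N_\xi}(\R)$ witness $\prH$.
\end{proof}

\section{Applications}\label{sc:appl}

Kaplansky asked whether every algebra norm on $C(K)$, for a compact Hausdorff
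space $K$, is equivalent to the supremum norm. Equivalently, is every
homomorphism from $C(K)$ into a Banach algebra continuous? Dales \cite{Da} and
Esterle \cite{E1,E2} gave counterexamples under CH, while Solovay and Woodin
showed that a positive answer is consistent; see \cite{DW1}. Woodin \cite{Wo}
then obtained a counterexample with $\cont=\omega_2$. Dumas \cite{Du} treated
$\omega_3$ Cohen reals, using a gap-2 morass.

Like them, we rely on the following ZFC theorem of Esterle \cite{E1,E2}; see
also \cite{DW2} and \cite[\S5.7]{Da2}. Recall that an ordered field is $\eta_1$
if, for any countable subsets $A<A'$, some element lies strictly between them.

\begin{fact}\label{f:est}
There is a real closed $\eta_1$-field $\mathbf R\supseteq\R$ such that the real
algebra of finite elements of $\mathbf R$ has a submultiplicative norm.
\end{fact}

The passage from a $\beta_1$ ultrapower to a homomorphism is known. We include
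the short argument.

\begin{theorem}\label{tm:kap}
If $\prH$ holds, then for every infinite compact Hausdorff space $K$ there is a
discontinuous homomorphism from $C(K)$ into a Banach algebra.
\end{theorem}

\begin{proof}
Let $\R^\omega/\ucal=\bigcup_{\xi<\oo}F_\xi$ witness $\prH$. We extend the
identity of $\R$ to an embedding of ordered fields
$\R^\omega/\ucal\to\mathbf R$, exhausting the fields $F_\xi$ in turn and taking
unions at limits. Suppose that it is defined on a real closed field
$F\subseteq F_\xi$, and let $a\in F_\xi\setminus F$. As $F$ is short, the cut of
$a$ in $F$ is determined by two countable sets. Its image is therefore filled in
$\mathbf R$, and the embedding extends to the real closure of $F(a)$.

By fact \ref{f:est}, the algebra of finite elements of $\R^\omega/\ucal$ has a
submultiplicative norm. Choose points $x_n\in K$ with pairwise disjoint open
neighbourhoods, and let $\theta(f)$ be the class of
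$\langle f(x_n):n<\omega\rangle$. Then $\theta$ is a homomorphism from $C(K,\R)$
into this normed algebra.

Let $f_n:K\to[0,1]$ be continuous, equal to $1$ at $x_n$, and zero outside the
chosen neighbourhood of $x_n$. The series $f=\sum_nf_n/(n+1)$ converges
uniformly. The map $\theta$ vanishes on its partial sums but not on $f$, so it
is discontinuous. It remains to complete and complexify.
\end{proof}

Together with fact \ref{f:spl} and theorem \ref{tm:H}, this gives our main
application.

\begin{corollary}
Suppose that CH holds and $\oo\le\kappa<\omega_\omega$, or that $V=L$ and
$\kappa$ has uncountable cofinality. After adding $\kappa$ random reals we have
$\cont=\kappa$, and for every infinite compact Hausdorff $K$ the algebra $C(K)$
has a discontinuous homomorphism into a Banach algebra, and an algebra norm
which is not equivalent to the supremum norm.
\end{corollary}

\begin{proof}
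For the norm take $\max(\|f\|_\infty,\|\theta(f)\|)$.
\end{proof}

We turn to the consequences of $\prE$. Dow and Hart \cite{DH1} proved that the
measure algebra does not embed into $\pfin$ under the Open Colouring Axiom. It
does embed in the specially designed models of \cite{BFZ}, and after adding
$\omega_2$ Cohen reals to a model of CH; see \cite{DH2}. The latter argument
uses a filtration which, by a theorem of Geschke \cite{Ge}, no complete Boolean
algebra of size at least $\omega_3$ can have. Nevertheless its conclusion
persists, and in a stronger form.

\begin{theorem}\label{tm:meas}
Assume $\prE$.
\begin{enumerate}
\item Every Boolean algebra of size at most $\cont$ with a strictly positive
finitely additive probability measure embeds into $\pfin$.
\item Every compact Hausdorff space of weight at most $\cont$ with a strictly
positive Radon probability measure is a continuous image of $\omega^*$.
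\end{enumerate}
\end{theorem}

\begin{proof}
(1) The measure algebra of the product space $2^{\R}$ is ccc. It is also
definable, because each of its elements is coded by a sequence of reals,
specifying the coordinates, and a Borel code. Given an algebra as in (1), its
metric completion is a probability algebra of Maharam type at most $\cont$. By
Maharam's theorem, this embeds into the measure algebra of $2^{\R}$.

(2) Let $K$ be such a space. The measure algebra $B$ of its measure has size at
most $\cont$, since finite unions of basic open sets are metrically dense in it.
By (1), $\omega^*$ maps onto the Stone space of $B$. Send each ultrafilter on $B$
to the unique point of $K$ all of whose open neighbourhoods belong to it. This
map is continuous, and it is onto because the measure is strictly positive.
\end{proof}

\begin{corollary}
The Lebesgue measure algebra embeds into $\pfin$ after adding $\omega_n$ Cohen
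reals to a model of CH, for any $n\ge1$. The same holds after adding $\kappa$
Cohen reals to $L$, for any $\kappa$ of uncountable cofinality.
\end{corollary}

Principle $\prE$ does not need a measure. The next theorem applies, for
instance, to every Suslin ccc forcing.

\begin{theorem}
Assume $\prE$. Let $P$ be a ccc poset on a set of reals which is definable from
ordinals and a real. Then the Boolean completion of $P$ embeds into $\pfin$.
\end{theorem}

\begin{proof}
Each element of the completion is the supremum of a countable subset of $P$,
and so it is coded by a real. For such subsets, $\bigvee A\le\bigvee A'$ iff
every condition below a member of $A$ is compatible with a member of $A'$. Hence
the completion is a definable ccc algebra.
\end{proof}

Two questions remain. We do not know whether $\prH$ holds after adding $\kappa$
Cohen reals for all the cardinals $\kappa$ considered here; the averaging in
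lemma \ref{lm:ultra} uses the measure. Nor do we know whether $S(\kappa)$ can be
omitted from theorems \ref{tm:E} and \ref{tm:H}. By \cite{JShS}, it fails for
all $\kappa\ge\omega_\omega$ under Chang's conjecture for $\omega_\omega$.

\end{document}
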